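\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Syst}{\mathrm{Syst}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\QF}{\mathrm{QF}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
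\newcommand{\ii}{\sqrt{-1}}

\begin{document}

\title[A Weyl law for differential systems]{Differential systems with given
quasi-Fuchsian monodromy obey a Weyl law}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Sigma$ be a compact oriented surface of genus $g\geq 2$, and let $\rho$ be a
quasi-Fuchsian representation of $\pi_1(\Sigma)$ in ${\rm SL}(2,\C)$. We count the
holomorphic connections with monodromy $\rho$ on the trivial rank two bundle, as the
complex structure of $\Sigma$ varies. If $\rho$ takes values in a lattice $\Gamma$, these
are the holomorphic curves in $\Gamma\backslash{\rm SL}(2,\C)$ in one homotopy class.
Over compact parts of an explicit Zariski open subset of the moduli space of Riemann
surfaces, the number of those of area at most $L$ is asymptotic to a constant times
$L^{6g-6}$. The constant depends on $\rho$ only through Mirzakhani's function, and the
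determinants of the connections equidistribute for the Masur--Veech measure. Over the
whole moduli space, the same asymptotic formula holds in the mean with respect to $\rho$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

This article is concerned with the size and the distribution of the fibers of the
monodromy map of holomorphic differential systems. Fix a compact connected oriented
surface $\Sigma$ of genus $g\geq 2$, and set
$$
G={\rm SL}(2,\C),\qquad \mathfrak g=\mathfrak{sl}(2,\C),\qquad n=6g-6 .
$$
Let $\T$, $\Mod$ and $\cM=\T/\Mod$ be the Teichm\"uller space, the mapping class group
and the moduli space of $\Sigma$.

A \emph{differential system} is a pair $(X,\theta)$ with $X\in\T$ and
$\theta\in H^0(X,K_X)\otimes\mathfrak g$. It defines the holomorphic connection $d+\theta$
on the trivial bundle over $X$. Let $\Syst$ be the invariant-theoretic quotient of the
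space of these pairs by conjugation; it is a normal complex space of dimension $n$.
For $s=(X,\theta)$ and $R>0$ we write $Rs=(X,R\theta)$. There are two natural holomorphic
maps from $\Syst$ to spaces of the same dimension:
$$
\Mon:\Syst\longrightarrow \Xi:={\rm Hom}(\pi_1(\Sigma),G)/\!\!/G ,
\qquad D:\Syst\longrightarrow\cQ .
$$
The first is the monodromy map. The second takes values in the bundle $\cQ\to\T$ of
holomorphic quadratic differentials, and is given by
$D(X,\theta)=\frac12\tr(\theta^2)=-\det\theta$.

A system with monodromy $\rho$ is the logarithmic derivative $\theta=F^{-1}dF$ of a
$\rho$--equivariant holomorphic map $F:\widetilde X\to G$. So, if $\rho$ takes values in a
discrete group $\Gamma$, the system gives a holomorphic map $X\to\Gamma\backslash G$,
well defined up to translation by $G$. The least area of its translates, for the standard
left invariant Hermitian metric, is
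$$
A(X,\theta)=\inf_{h\in G}\ \frac{\ii}{4}\int_X
\tr\big((h\theta h^{-1})\wedge(h\theta h^{-1})^*\big).
$$
We call this number the \emph{area} of the system, whatever the monodromy is.

Let $\QF\subset\Xi$ be the open set of quasi-Fuchsian representations. For $\rho\in\QF$,
the translation length $\ell_\rho$ in hyperbolic $3$--space extends continuously to the
space $\MF$ of measured foliations. Let $\mu$ be the Thurston measure on $\MF$. The
\emph{Mirzakhani function} is
$$
B(\rho)=\mu(\{\cF\in\MF\mid \ell_\rho(\cF)\leq 1\}).
$$
Let $m$ be the Masur--Veech measure on $\cQ$ (normalizations are fixed in Section
\ref{sec2}). For a Borel subset $\cK\subset\cM$, let $V(\cK)$ be the volume, for $D^*m$,
of the orbifold
$$
\{(X,\theta)\in\Syst\mid [X]\in\cK,\ A(X,\theta)\leq 1\}/\Mod .
$$
This defines a finite measure $V$ on $\cM$, absolutely continuous and of full support.
Finally, let $\cM^*\subset\cM$ be the set of Riemann surfaces $X$ for which the kernel of
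the multiplication map
\begin{equation}\label{mult}
{\rm Sym}^2H^0(X,K_X)\longrightarrow H^0(X,K_X^2)
\end{equation}
contains no nonzero tensor of rank at most three. It is a nonempty Zariski open subset.
It is all of $\cM$ for $g=2$, and the non-hyperelliptic locus for $g=3$.

Denote by $N_\rho(\cK,L)$ the number of isolated points $(X,\theta)$ of $\Mon^{-1}(\rho)$
with $[X]\in\cK$ and $A(X,\theta)\leq L$. We prove the following (see also Theorem
\ref{thm-equi}).

\begin{theorem}\label{thm-main}
Set $c_g=2^{4g-6}/(\pi^{6g-6}\,b_g)$, where $b_g$ is Mirzakhani's constant, as normalized
in Theorem \ref{thm-orbit}.
\begin{enumerate}
\item Let $\cK\subset\cM^*$ be a compact set whose boundary has measure zero. For every
$\rho\in\QF$, all points of $\Mon^{-1}(\rho)$ over $\cK$ of sufficiently large area are
isolated, and
$$
\lim_{L\to\infty}\frac{N_\rho(\cK,L)}{L^{6g-6}}\,=\,c_g\,B(\rho)\,V(\cK).
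$$
\item For $\cK=\cM$ the same formula holds, with convergence in $L^1_{\rm loc}(\QF)$.
\end{enumerate}
\end{theorem}

It should be stressed that (1) holds for each individual $\rho$, and so applies to
representations into lattices. For an individual $\rho$ and $\cK=\cM$ we obtain only the
lower bound; see Remark \ref{rem-open}.

The local study of $\Mon$ was begun by Calsamiglia, Deroin, Heu and Loray \cite{CDHL},
who showed that for $g=2$ it is a local biholomorphism at the irreducible systems. Biswas
and Dumitrescu \cite{BD} proved that it is generically immersive in every genus, and
Markovi\'c and To\v si\'c \cite{MT} determined its critical locus.

The motivation for these works was the question of Ghys \cite{Gh} and of Huckleberry and
Winkelmann \cite{HW}: do compact quotients of $G$ contain curves of genus at least two?
The first systems with Fuchsian monodromy were found in \cite{BDHH1}, and the first such
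curves in \cite{BDHH2}. Lin and Markovi\'c \cite{LM} then settled the question for every
cocompact lattice. They proved that the fiber of $\Mon$ over any discrete faithful
representation is nonempty, and has dense image in $\cM$. Their paper is the closest to
the present one. For quasi-Fuchsian monodromy, Theorem \ref{thm-main} replaces existence
by an asymptotic count, and density by equidistribution (see Corollaries \ref{cor-MV} and
\ref{cor-curves}). We do not use the theorems of \cite{LM}, but we follow that paper in
moving $\rho$ to infinity by mapping classes, and comparing $\Mon$ with $D$ there by the
WKB method.

The proof is arranged as follows. To count the fiber over $\rho$, we count, for each
$\phi\in\Mod$, the systems of size about $R=\sqrt L$ with monodromy $\rho\circ\phi$ over a
fixed compact part of $\T$. About $R^n$ mapping classes contribute, and each contributes
about $R^n$ systems. Section \ref{sec2} studies the map $D$, and Section \ref{sec3}
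contains the WKB estimates. These estimates do not describe $\Mon$ near the differentials
with multiple zeros, and the growth of a holomorphic map in several variables does not by
itself bound the number of its zeros \cite{CS}. This is overcome in Section \ref{sec4}.
The zeros in question accumulate on a countable union of totally real manifolds, and this
is enough for a B\'ezout bound of the right order (Proposition \ref{prop-upper}). In
Section \ref{sec5} we show that, where the zeros of the differential are simple and $D$
is unramified, the fiber is a small perturbation of a lattice, and we compute its covolume
(Proposition \ref{prop-local}). In Section \ref{sec6} the contributions are added up by
means of Mirzakhani's orbit counting theorem.

\section{The quadratic differential of a differential system}\label{sec2}

In this section we collect the facts on quadratic differentials that will be needed, and
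we compute the degree of $D$ and the Jacobian of $\Mon$.

Let $\cS$ be the set of isotopy classes of essential simple closed curves on $\Sigma$.
The intersection number $i(\cdot,\cdot)$ embeds $\MF$ (with $0$ included) in
$\R_{\geq0}^{\cS}$; see \cite{FLP}. We normalize $\mu$ as the limit of
$T^{-n}\sum_c\delta_{c/T}$, where $c$ runs over the integral simple multicurves.

For a nonzero $q\in\cQ$, let $\cF(q)$ and $\cG(q)$ be the measured foliations with
transverse measures $|\re\sqrt q|$ and $|\im\sqrt q|$, and put $\|q\|=\int|q|$. The map
$q\mapsto(\cF(q),\cG(q))$ is a homeomorphism onto an open subset of $\MF\times\MF$
\cite{GM}. The Masur--Veech measure $m$ is the pullback of $\mu\times\mu$. Thus
$m=\int\nu_\cF\,d\mu(\cF)$, where $\nu_\cF$ is the pullback of $\mu$ by $\cG$ to the set
$$
S(\cF)=\{q\in\cQ\mid q\neq0,\ \cF(q)=\cF\}.
$$
We shall use the following standard facts.

\begin{enumerate}
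\item[(Q1)] For $q\neq 0$ on $X$, the extremal lengths of $\cF(q)$ and $\cG(q)$ and their
intersection number are all equal to $\|q\|$. For every $\cF'\in\MF$,
$$
i(\cF',\cG(q))^2\leq \Ext_X(\cF')\,\Ext_X(\cG(q)),
$$
with equality only if $\cF'$ is a multiple of $\cF(q)$. Moreover,
$\Ext_X(\cF')=\max_{\cG\neq0}i(\cF',\cG)^2/\Ext_X(\cG)$. See \cite{HM} and
\cite[Theorem 5.1]{GM}.

\item[(Q2)] The strata of $\cQ$ are complex submanifolds with local period coordinates,
which are integral combinations of periods of saddle connections. On the open stratum
$\cQ^{\rm s}$ of differentials with simple zeros, the coordinate is the class
$z=[\sqrt q]\in H^1(\widehat X,\C)^-\cong\C^n$, where $\widehat X$ is the spectral double
cover. Locally, $\cF(q)$ is a function of $\re z$ and $\cG(q)$ is a function of $\im z$.
On both factors $\mu$ corresponds to the same Lebesgue measure, since in both cases the
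integral multicurves are given by integrality on the edges of a triangulation by saddle
connections. The $m$--volume of $\{\|q\|\leq1\}/\Mod$ is finite. See \cite{Ma1,Ve}.

\item[(Q3)] The leaf space of $\cF(q)$ on the universal cover is a real tree with
countably many branch points, which depends only on the class of $\cF(q)$ in $\MF$.
Transverse arcs embed isometrically in it, and a zero of order $k$ maps to a point of
valence at least $k+2$. For $\mu$--almost every foliation all branch points are
trivalent. Hence the $\cF(q)$, for $q$ with a multiple zero, form a $\mu$--null set.

\item[(Q4)] For $q\neq0$, the directions of the flat cylinders of $q$ are dense
\cite{Ma2}. In almost every direction, the straight line foliation has no saddle
connection and is uniquely ergodic \cite{KMS}.
\end{enumerate}

By Kempf--Ness theory \cite{Sc}, the pairs $(X,\theta)$ that have minimal $L^2$ norm in
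their orbit map properly onto $\Syst$, with the ${\rm SU}(2)$--orbits as fibers.
Consequently, nearby points of $\Syst$ have nearby representatives, and $A$ is continuous.
It is also $\Mod$--invariant, and
\begin{equation}\label{size}
A(Rs)=R^2A(s),\qquad A(s)\geq\|D(s)\| .
\end{equation}
No other property of $A$ will be used. Let $\T^*$, $\cQ^*$ and $\Syst^*$ be the parts of
$\T$, $\cQ$ and $\Syst$ that lie over $\cM^*$.

\begin{lemma}\label{lem-deg}
The subset $\cM^*$ is Zariski open and nonempty. The map $D:\Syst^*\to\cQ^*$ is proper and
finite, and it vanishes only on the zero section. Its degree $d_g$ is given by $d_2=1$ and
$$
d_g=2\prod_{a=0}^{g-4}\binom{g+a}{g-3-a}\Big/\binom{2a+1}{a}\qquad(g\geq3).
$$
\end{lemma}

\begin{proof}
The complement of $\cM^*$ is the image of a closed subvariety of a projective bundle, so
it is Zariski closed. A nonzero tensor of rank at most two is a product of two nonzero
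forms, and is not in the kernel of \eqref{mult}. A tensor of rank three in the kernel gives
a relation $\omega_1\omega_2=\omega_3^2$ between independent forms. Write
$\omega_3/\omega_1=a'/a$, where $a,a'$ are sections without common zero of a line bundle
$\mathcal L$. Then $\omega_1=a^2t$ with $t\in H^0(X,K_X\otimes\mathcal L^{-2})$, and
$a\otimes a't-a'\otimes at$ is a nonzero element of the kernel of the Petri map of
$\mathcal L$. This does not happen on a general curve \cite{Gi}.

The group $G$ acts on $\mathfrak g$ as ${\rm SO}(3,\C)$. By classical invariant theory,
$\theta\mapsto\frac12\tr(\theta\otimes\theta)$ identifies the quotient of
$H^0(X,K_X)\otimes\mathfrak g$ by ${\rm O}(3,\C)$ with the cone $C_X$ of symmetric tensors
of rank at most three. The quotient by ${\rm SO}(3,\C)$ is finite over $C_X$, of degree two
if $g\geq3$ and one if $g=2$. The cone $C_X$ has dimension $3g-3$. For $X\in\T^*$ it meets
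the kernel of \eqref{mult} only at $0$. So \eqref{mult} restricts to a finite surjection
on $C_X$, proper locally uniformly in $X$, whose degree is that of the projective variety
$\mathbb P(C_X)$. This degree is the displayed product \cite{HT}.
\end{proof}

Thus $d_g=1,\,2,\,8,\,40,\,224$ for $g=2,\dots,6$.

Let $\vol$ be the measure on the irreducible part of $\Xi$ defined by Goldman's holomorphic
symplectic form \cite{Go1}. The next lemma is known (compare \cite[Section 8]{LM}).

\begin{lemma}\label{lem-vol}
On the systems with irreducible monodromy, $\Mon$ and $D$ have the same critical points,
and $\Mon^*\vol$ is a constant multiple of $D^*m$.
\end{lemma}

\begin{proof}
Trivialize the universal curve smoothly, and regard a family of systems as a family of
flat connection forms $\theta$ on $\Sigma$. Up to a constant, the Goldman form pulls back
to the exterior derivative of the $1$--form
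$\dot\theta\mapsto\int\tr(\theta\wedge\dot\theta)$. If the complex structure varies by the
Beltrami differential $\xi$, then $\dot\theta^{0,1}=\xi\theta$. So this $1$--form is a
nonzero constant multiple of $\int\xi q$, where $q=D(X,\theta)$; this is the pullback by
$D$ of the Liouville form of $\cQ=T^*\T$. Hence $\Mon$ and $D$ pull back the two
symplectic forms to proportional forms.

The same computation, applied to $\sqrt q$ on $\widehat X$, shows that on $\cQ^{\rm s}$
the Liouville form is a constant multiple of the cup product $z\cup dz$. So the symplectic
volume of $\cQ$ is a Lebesgue measure in period coordinates. Its ratio to $m$ is locally
constant on the connected set $\cQ^{\rm s}$, hence constant.
\end{proof}

\section{Traces of the monodromy of large systems}\label{sec3}

In this section we show that a large system with prescribed monodromy has an almost
prescribed foliation $\cF(q)$.

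For a loop $\gamma$, put $\tau_\gamma(s)=\tr\Mon(s)(\gamma)$. A curve $\gamma\in\cS$ is
\emph{admissible} for $q$ if it has a piecewise smooth representative that avoids the
zeros of $q$, and along which there is a single-valued branch of $\sqrt q$ with
$\re\sqrt q(\gamma')>0$. This is an open condition on $q$. The period
$Z_\gamma(q)=\int_\gamma\sqrt q$ is then locally a holomorphic function of $q$, and
\begin{equation}\label{reZ}
\re Z_\gamma(q)=i(\gamma,\cF(q))>0,
\end{equation}
because transverse curves realize the intersection number.

The following estimates are classical. For differential systems they appear in
Mochizuki's appendix to \cite{BDHH1} and in \cite[Section 4]{LM}.

\begin{lemma}\label{lem-wkb}
Let $s_0\in\Syst$ and $q_0=D(s_0)$. Given $\gamma\in\pi_1(\Sigma)$ and $\varepsilon>0$,
the following hold uniformly for $s$ in a neighborhood of $s_0$, as $R\to\infty$.
\begin{enumerate}
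\item $\log^+|\tau_\gamma(Rs)|=O(R)$.
\item If $q_0\neq0$, then
$\log^+|\tau_\gamma(Rs)|\leq R\,(i(\gamma,\cF(q_0))+\varepsilon)$.
\item If $\gamma$ is admissible for $q_0$, there is a continuous function $u_\gamma$ with
$$
\tau_\gamma(Rs)=\exp\big(RZ_\gamma(D(s))+u_\gamma(s)+o(1)\big),
$$
and the exponent is holomorphic in $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent the systems near $s_0$ by nearby $1$--forms $\theta$ on $\Sigma$. The monodromy
along $\gamma:[0,1]\to\Sigma$ is $F(1)$, where $F'=RF\theta(\gamma')$ and $F(0)=1$.
Gronwall's inequality gives (1).

Suppose that $\gamma$ avoids the zeros of $q_0$. Choose a branch of $\sqrt q$ along
$\gamma$, put $a=\sqrt q(\gamma')$, and choose a frame $P(t)$ of eigenvectors of $\theta$,
depending continuously on $\theta$. Then $Y=P(0)^{-1}FP$ satisfies
$$
Y'=Y\big(Ra\,{\rm diag}(1,-1)+b\big),\qquad Y(0)=1,
$$
where $b=P^{-1}P'$ is bounded. Hence $\log\|Y(1)\|\leq R\int|\re a|+O(1)$. Choosing the
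representative of $\gamma$ to have almost minimal transverse measure gives (2).

In case (3) we may take $P(1)=P(0)$ and $\re a\geq a_0>0$. The columns $y_1,y_2$ of
$\exp(-R\int_0^ta)\,Y(t)$ are bounded, and
$$
y_1'=b_{11}y_1+b_{21}y_2,\qquad y_2'=-2Ra\,y_2+b_{12}y_1+b_{22}y_2 .
$$
The second equation gives $y_2(t)=O(e^{-2Ra_0t}+1/R)$. The first then gives
$y_1(1)=\exp(\int b_{11})\,y_1(0)+O(1/R)$. Taking the trace proves (3), with
$u_\gamma=\int b_{11}$.
\end{proof}

The next lemma is a variant of one in \cite[Section 5]{LM}.

\begin{lemma}\label{lem-sep}
Let $q\neq0$ and $\cF'\neq\cF(q)$. Then there is $\gamma\in\cS$ such that either
$i(\gamma,\cF')>i(\gamma,\cF(q))$, or $\gamma$ is admissible for $q$ and
$i(\gamma,\cF')<i(\gamma,\cF(q))$.
\end{lemma}

\begin{proof}
Suppose not. Then $i(\cdot,\cF')\leq i(\cdot,\cF(q))$ on $\MF$, with equality on
admissible curves. By (Q1), $\Ext_X(\cF')\leq\|q\|$.

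Let $\cG_t$ be the straight line foliation of $q$ in the direction
$t\in(-\pi/2,\pi/2)$, so that $\cG_0=\cG(q)$. Take a generic direction $t$ as in (Q4), and
core curves $\gamma_k$ of cylinders whose directions tend to $t$. They are admissible.
Divided by their flat lengths, they subconverge to a nonzero foliation that has zero
intersection number with $\cG_t$, and is therefore a multiple of $\cG_t$. It follows that
$i(\cG_t,\cF')=i(\cG_t,\cF(q))$. Letting $t\to0$, we get $i(\cG(q),\cF')=\|q\|$. This is
the case of equality in (Q1), and it forces $\cF'=\cF(q)$, a contradiction.
\end{proof}

Let $\rho_k\in\Xi$ and $R_k\to\infty$. We say that $(\rho_k,R_k)$ \emph{tends to}
$\cF\in\MF$ if
$$
R_k^{-1}\log^+|\tr\rho_k(\gamma)|\longrightarrow i(\gamma,\cF)
\qquad\text{for all }\gamma\in\cS .
$$
Since $\ell_\rho(\gamma)-2\log^+|\tr\rho(\gamma)|$ is bounded by an absolute constant,
this means that $\ell_{\rho_k}/(2R_k)\to\cF$ in $\R^{\cS}$.

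\begin{corollary}\label{cor-sep}
Suppose that $(\rho_k,R_k)$ tends to $\cF$. Let $\Omega\subset\Syst$ be a compact set such
that $D(\Omega)$ meets neither $S(\cF)$ nor the zero section. Then there is a finite set
$\cS'\subset\cS$ such that, for all large $k$ and all $s\in\Omega$,
$$
\max_{\gamma\in\cS'}|\tau_\gamma(R_ks)-\tr\rho_k(\gamma)|\geq1 .
$$
\end{corollary}

\begin{proof}
For $s_0\in\Omega$, take the curve $\gamma$ given by Lemma \ref{lem-sep} for $D(s_0)$ and
$\cF$. By Lemma \ref{lem-wkb}(2) or (3), one of the two traces tends to infinity
exponentially faster than the other, uniformly for $s$ near $s_0$. Now use the
compactness of $\Omega$.
\end{proof}

\section{A B\'ezout bound for the monodromy map}\label{sec4}

This section gives an upper bound for the fibers of $\Mon$ that is valid whatever the
multiplicities of the zeros of $q$ are.

A compact set $S\subset\C^n$ is \emph{B--regular} if every continuous real function on $S$
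is a uniform limit of functions that are continuous and plurisubharmonic near $S$. A
compact subset of a totally real submanifold is B--regular: add to a smooth function a
large multiple of the squared distance to the submanifold. By a theorem of Sibony
\cite[Proposition 1.9]{Si}, a compact set that is a countable union of B--regular compact
sets is B--regular.

\begin{lemma}\label{lem-cutoff}
Let $\Delta''\Subset\Delta'\Subset\Delta$ be balls in a holomorphic chart of $\cQ$, with
$\overline\Delta$ contained in the chart and disjoint from the zero section. For every
$\cF\in\MF$ there is a smooth function $\chi\geq0$ with compact support in $\Delta'$, such
that $\chi\geq1$ on $\Delta''$ and $\chi$ is plurisubharmonic on a neighborhood of
$S=S(\cF)\cap\overline\Delta$.
\end{lemma}

\begin{proof}
Let $q\in S(\cF)$. By (Q3), the real part of the period of a saddle connection of $q$ is,
up to sign, a distance between two branch points of the tree of $\cF$. These distances
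generate a countable group, independent of $q$. So, in a period chart $z$ of any stratum,
$S(\cF)$ lies in countably many of the totally real submanifolds
$\{\re z={\rm constant}\}$. Countably many charts cover all the strata. Therefore, $S$ is
B--regular.

It follows that there is a plurisubharmonic function $h$ near $S$, smooth after
convolution, with $h>1$ on $S\cap\overline{\Delta''}$ and $h<0$ on $S\setminus\Delta'$.
Compose it with a smooth convex nondecreasing function that vanishes on $(-\infty,0]$ and
takes the value $1$ at $1$. The result $\chi_0$ is plurisubharmonic near $S$. Let
$\chi_1\geq0$ be a smooth function with compact support in $\Delta'$ that equals $1$ on
$\Delta''$. Then $\chi=\zeta\chi_0+(1-\zeta)\chi_1$ has the required properties, where
$\zeta$ is a cutoff function equal to $1$ near $S$ and supported close enough to $S$.
\end{proof}

\begin{proposition}\label{prop-upper}
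Let $\Omega\subset\Syst^*$ be a compact set disjoint from the zero section. There are
constants $C$ and $R_0$ such that, for all $R\geq R_0$ and all discrete faithful $\rho$,
$$
\#\{s\in\Omega\mid\Mon(Rs)=\rho\}\leq CR^n .
$$
\end{proposition}

\begin{proof}
Otherwise there are $R_k\to\infty$ and discrete faithful $\rho_k$ for which this set has
more than $kR_k^n$ elements. By Lemma \ref{lem-wkb}(1), we may assume that
$\ell_{\rho_k}/(2R_k)$ converges pointwise on $\pi_1(\Sigma)$. A nonzero limit of this kind
is the length function of a small action on a real tree \cite{MS,Be}, and hence, by
Skora's theorem \cite{Sk}, the intersection function of a measured foliation. Thus
$(\rho_k,R_k)$ tends to some $\cF\in\MF$, possibly zero.

Take balls $\Delta_n\Subset\cdots\Subset\Delta_0\Subset\Delta$ in a chart of $\cQ^*$, with
$\Delta$ as in Lemma \ref{lem-cutoff}. Finitely many such balls $\Delta_n$ cover
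$D(\Omega)$, and the fibers of $D$ over $\cQ^*$ have at most $d_g$ points. So we reach a
contradiction if we show that only $O(R_k^n)$ points of $\Delta_n$ have the form $D(s)$
with $\Mon(R_ks)=\rho_k$.

For $1\leq j\leq n$, Lemma \ref{lem-cutoff} gives $\chi_j\geq0$, supported in
$\Delta_{j-1}$, with $\chi_j\geq1$ on $\Delta_j$. All the $\chi_j$ are plurisubharmonic
on an open neighborhood $W$ of $S(\cF)\cap\overline\Delta$. Apply Corollary \ref{cor-sep}
to the set $D^{-1}(\overline\Delta\setminus W)$, which is compact by Lemma \ref{lem-deg},
and let $\cS'$ be the resulting set of curves. For $q\in\Delta$, let $s_1,\dots,s_{d_g}$
be the points of $D^{-1}(q)$, repeated according to multiplicity. Let $\Phi_k(q)$ be the
vector of coefficients of the polynomial
$$
\prod_{l=1}^{d_g}\ \sum_{\gamma\in\cS'}
\big(\tau_\gamma(R_ks_l)-\tr\rho_k(\gamma)\big)\,T_\gamma
$$
in the indeterminates $T_\gamma$. The map $\Phi_k$ is holomorphic on $\Delta$, and it
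vanishes at the points that we want to count. The norm of a product of $d_g$ linear forms
is comparable to the product of their norms. So there are constants $C_1,c_1>0$ such that,
for large $k$,
$$
|\Phi_k|^2+1\leq e^{C_1R_k}\ \text{ on }\Delta,\qquad
|\Phi_k|\geq c_1\ \text{ on }\Delta\setminus W .
$$

The zero set of $\Phi_k$ lies in $W$, so $\chi_n$ is plurisubharmonic on it. An irreducible
component of positive dimension is noncompact, and $\chi_n$ has compact support in
$\Delta$. By the maximum principle, $\chi_n$ vanishes on such a component. Hence all zeros
of $\Phi_k$ in $\Delta_n$ are isolated.

We bound their number by a form of the Chern--Levine--Nirenberg inequality (compare
\cite{FS}). For $0<\varepsilon<1$, the function
$$
u=\log(|\Phi_k|^2+\varepsilon)-C_1R_k
$$
is smooth, plurisubharmonic and nonpositive on $\Delta$. On $\Delta\setminus W$ we have
$|u|=O(R_k)$, uniformly in $\varepsilon$. Let $\omega$ be the Euclidean K\"ahler form, and
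put $M_j=\int_{\Delta_j}(dd^cu)^j\wedge\omega^{n-j}$. Integration by parts gives
$$
M_j\leq\int\chi_j\,(dd^cu)^j\wedge\omega^{n-j}
=\int u\,dd^c\chi_j\wedge(dd^cu)^{j-1}\wedge\omega^{n-j}.
$$
The last integrand is nonpositive on $W$. Its integral over the complement of $W$ is at
most $C_2R_kM_{j-1}$, with $C_2$ independent of $k$ and $\varepsilon$. Consequently,
$M_n=O(R_k^n)$, uniformly in $\varepsilon$.

Near an isolated zero of $\Phi_k$, the measures $(dd^cu)^n$ converge as
$\varepsilon\to0$ to $(dd^c\log|\Phi_k|^2)^n$. This measure has an atom at the zero, of
mass at least a positive constant depending only on $n$ \cite[Chapter III]{De}. So
$\Phi_k$ has $O(R_k^n)$ zeros in $\Delta_n$.
\end{proof}

\section{Systems whose determinant has simple zeros}\label{sec5}

In this section we determine the fibers of $\Mon$ asymptotically over
$\cQ^*\cap\cQ^{\rm s}$, by using traces adapted to a pants decomposition.

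A \emph{system of curves} consists of the following elements of $\cS$.
\begin{itemize}
\item A pants decomposition $\gamma_1,\dots,\gamma_{3g-3}$ in which each $\gamma_j$
borders two distinct pairs of pants. These two, glued along $\gamma_j$, form an open
four-holed sphere $\Sigma_j\subset\Sigma$.
\item For each $j$, a curve $\delta_j\subset\Sigma_j$ that meets $\gamma_j$ twice, and the
two curves $\delta_j^{\pm}\subset\Sigma_j$ that meet both $\gamma_j$ and $\delta_j$ twice.
The curves $\delta_j^\pm$ differ by a Dehn twist along $\gamma_j$.
\item Curves $\beta_1,\dots,\beta_{2g}$ that form a basis of $H_1(\Sigma,\Z/2)$.
\end{itemize}
Put $I(\cF)=(i(\gamma_j,\cF),\,i(\delta_j,\cF))_j\in\R^n$. Let $E$ be the group of
characters $\pi_1(\Sigma)\to\{\pm1\}$ that are trivial on all the $\gamma_j$. It has order
$2^g$, and its elements are trivial on each $\pi_1(\Sigma_j)$.

\begin{lemma}\label{lem-curves}
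For every $q_0\in\cQ^{\rm s}$ there is a system of curves with the following properties,
for $q$ in a neighborhood of $q_0$.
\begin{enumerate}
\item All its curves are admissible for $q$, and
$i(\delta_j^+,\cF(q))>i(\delta_j^-,\cF(q))$.
\item The map $Z=(Z_{\gamma_j},Z_{\delta_j})_j$ is a holomorphic chart, and
$Z_{\beta_l}=\Lambda_l(Z)$ for some linear forms $\Lambda_l$ with real coefficients.
\item If $S(\cF)$ meets this chart, it is given there by $\re Z=I(\cF)$, and
$\nu_\cF=2^{6-5g}\,d(\im Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any system of curves. Let $(m_j,t_j)$ be Dehn--Thurston coordinates on the
region where all $m_j=i(\gamma_j,\cdot)$ are positive \cite{PH}. The integral multicurves
are the integral points for which the sum of the $m_j$ around each pair of pants is even.
They lie in a lattice of index $2^{2g-3}$, so $\mu=2^{3-2g}\prod dm_j\,dt_j$.

When $t_j$ is large compared with all the $m_l$, we have $i(\delta_j,\cdot)=2t_j+h_j$,
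where $h_j$ is a piecewise linear function of the $m_l$ alone. Similar formulas hold for
$\delta_j^\pm$. A Dehn twist changes $t_j$ by $m_j$, so, with a suitable labeling,
$i(\delta_j^+,\cdot)-i(\delta_j^-,\cdot)=2m_j>0$ there. We obtain a nonempty open cone
$O\subset\MF$ on which these inequalities hold, and on which $I$ is linear with
determinant $2^{3g-3}$. On $O$, therefore,
\begin{equation}\label{jac}
\mu=2^{6-5g}\,I^*({\rm Lebesgue}).
\end{equation}

Next, vary the imaginary parts of the periods of $q_0$ slightly, keeping the real parts
fixed. The resulting differentials $q'$ are related to $q_0$ by piecewise affine
homeomorphisms that preserve the marking, the zeros and the form $\pm\re\sqrt q$. The
foliations $\cG(q')$ fill a neighborhood of $\cG(q_0)$; let $O'$ be the open cone over it.
A curve in $\cS\cap O'$ is the core of a horizontal cylinder of some $q'$, so it is
admissible for $q_0$. Note that $\cF(q_0)\notin O'$.

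The pairs of fixed points of pseudo-Anosov classes are dense in
$\mathbb P\MF\times\mathbb P\MF$ \cite{MP}. Take a pseudo-Anosov class with attracting
foliation in $O'$ and repelling foliation in $O$. A high power $\psi$ of it sends all the
curves of our system into $O'$, and satisfies $\psi^{-1}\cF(q_0)\in O$. Replace the
system of curves and $O$ by their images under $\psi$. Then (1) holds.

The periods $Z_\gamma$ are real linear combinations of period coordinates. By
\eqref{reZ}, $\re Z=I(\cF(q))$, and this is an open map near $q_0$. So $Z$ is an invertible
real linear transform of the period coordinates, which proves (2). Finally, (3) follows
from the injectivity of $I$ on $O$, together with \eqref{jac} and (Q2).
\end{proof}

\begin{lemma}\label{lem-traces}
Let $\rho\in\QF$ and $\rho'\in\Xi$ have the same nonzero traces on all the $\gamma_j$ and
$\delta_j$. Suppose that both satisfy $|\tr\delta_j^+|>|\tr\delta_j^-|$ for all $j$. Then
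$\rho'=\epsilon\rho$ for some $\epsilon\in E$.
\end{lemma}

\begin{proof}
By the Fricke relation for the four-holed sphere \cite{Go3}, the traces of $\delta_j^\pm$
are the two roots of a monic quadratic polynomial whose coefficients depend only on the
traces of $\gamma_j$, of $\delta_j$ and of the boundary curves of $\Sigma_j$. So $\rho$
and $\rho'$ have the same trace on $\delta_j^+$. These seven traces determine a character
of $\pi_1(\Sigma_j)$. As $\rho$ is irreducible on $\pi_1(\Sigma_j)$, the two flat
$G$--bundles are isomorphic over $\Sigma_j$.

The $\Sigma_j$ cover $\Sigma$, and they overlap in pairs of pants. On a pair of pants
$\rho$ is again irreducible, so the isomorphisms agree there up to sign. Hence the
associated flat ${\rm PSL}(2,\C)$--bundles are isomorphic, that is, $\rho'=\epsilon\rho$
for a character $\epsilon$ with values in $\{\pm1\}$. Comparing traces gives
$\epsilon(\gamma_j)=1$.
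\end{proof}

Let $\Syst^{\rm reg}\subset\Syst^*$ be the open set of systems $s$ such that
$D(s)\in\cQ^{\rm s}$ and $D$ is a local biholomorphism at $s$. Note that $\Syst$ is smooth
over $\cQ^{\rm s}$: if $D(s)$ is not a square, then $\theta$ takes values in no Borel
subalgebra, so its orbit is closed and its stabilizer is $\{\pm1\}$. For a function $f$ on
$\Syst^*$, put $D_*f(q)=\sum_{D(s)=q}f(s)$.

\begin{proposition}\label{prop-local}
Let $\rho_k\in\QF$, and suppose that $(\rho_k,R_k)$ tends to $\cF$. Put
$Y_k=\{s\in\Syst^*\mid\Mon(R_ks)=\rho_k\}$.
\begin{enumerate}
\item For every continuous $h\geq0$ with compact support in $\cQ^*\cap\cQ^{\rm s}$,
$$
\limsup_{k\to\infty}\ R_k^{-n}\sum_{s\in Y_k}h(D(s))
\leq\frac{d_g}{2^{g}\pi^{n}}\int h\,d\nu_\cF .
$$
\item For every continuous $f$ with compact support in $\Syst^{\rm reg}$,
$$
\lim_{k\to\infty}R_k^{-n}\sum_{s\in Y_k}f(s)
=\frac{1}{2^{2g}\pi^{n}}\int D_*f\,d\nu_\cF .
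$$
\end{enumerate}
\end{proposition}

\begin{proof}
By a partition of unity, we may assume that $h$, respectively $D_*f$, is supported in the
interior of a small box $P$ in a chart $Z$ given by Lemma \ref{lem-curves}. In (2) we may
also assume that $f\geq0$ is supported in a single sheet of $D$ over $P$, and we then work
on that sheet. If the support misses $S(\cF)$, both sides vanish for large $k$ by
Corollary \ref{cor-sep}. So assume that it meets $S(\cF)$, and put $x=I(\cF)$.

Let $P'\Supset P$ be a slightly larger box. By Lemma \ref{lem-wkb}(3), on
$D^{-1}(\overline{P'})$ the traces of $\Mon(R_ks)$ on the $n$ curves $\gamma_j,\delta_j$
are the exponentials of the components of $R_k\Psi_k(s)$, where $\Psi_k$ is holomorphic
and
\begin{equation}\label{psi}
R_k\Psi_k=R_k\,Z\circ D+u+o(1)
\end{equation}
uniformly, with $u$ continuous. Write the corresponding traces of $\rho_k$ as the
exponentials of the components of $w_k\in\C^n$, with $\im w_k$ bounded. Then
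$w_k/R_k\to x$. The two sets of traces agree exactly when
\begin{equation}\label{quant}
\Psi_k(s)=a_p:=\frac{w_k+2\pi\ii\,p}{R_k}\qquad\text{for some }p\in\Z^n .
\end{equation}
A solution of \eqref{quant} satisfies $Z(D(s))=a_p+O(1/R_k)$. By Lemma
\ref{lem-curves}(3), on $P'$ we have
\begin{equation}\label{riem}
R_k^{-n}\sum_p\delta_{a_p}\ \longrightarrow\
\frac{2^{5g-6}}{(2\pi)^{n}}\,\nu_\cF=\frac{\nu_\cF}{2^{g}\pi^{n}}\, .
\end{equation}
For $a_p\in P$ and $k$ large, Rouch\'e's theorem shows that \eqref{quant} has as many
solutions in $D^{-1}(P')$, with multiplicity, as the equation $Z\circ D=a_p$, namely
$d_g$. This proves (1).

In case (2) there is exactly one solution $s_p$ on our sheet for each $p$ with
$a_p\in P$. These $p$ form a box in $\Z^n$. By Lemmas \ref{lem-curves}(1) and
\ref{lem-wkb}(3), the hypotheses of Lemma \ref{lem-traces} hold for large $k$. Therefore,
$$
\Mon(R_ks_p)=\epsilon_p\,\rho_k,\qquad\epsilon_p\in E .
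$$
The traces on the $\beta_l$ are nonzero, so $s_p\in Y_k$ if and only if $\epsilon_p=1$. It
remains to find how often this happens.

Let $v$ be a standard basis vector of $\Z^n$. The points $s_p$ and $s_{p+v}$ are at
distance $O(1/R_k)$. So \eqref{psi} and \eqref{quant} give
$$
R_k\big(Z(D(s_{p+v}))-Z(D(s_p))\big)=2\pi\ii\,v+o(1),
$$
uniformly in $p$. Applying Lemma \ref{lem-wkb}(3) to $\beta_l$, we get
$$
\frac{\epsilon_{p+v}(\beta_l)}{\epsilon_p(\beta_l)}
=\frac{\tau_{\beta_l}(R_ks_{p+v})}{\tau_{\beta_l}(R_ks_p)}
=\exp\big(2\pi\ii\,\Lambda_l(v)\big)+o(1).
$$
The left side is $\pm1$, so the error term vanishes for large $k$. Thus the formula
$\kappa(v)(\beta_l)=\exp(2\pi\ii\,\Lambda_l(v))$ defines a homomorphism
$\kappa:\Z^n\to E$, and $\epsilon_{p'}=\kappa(p'-p)\,\epsilon_p$ throughout the box.

We claim that $\kappa$ is surjective. By \eqref{reZ} and homogeneity, the identities
$i(\beta_l,\cdot)=\Lambda_l\circ I$ hold on a nonempty open cone of $\MF$. A nontrivial
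$\epsilon\in E$ has the form $(-1)^{i(c,\cdot)}$ for some $c\in\cS$. The mapping classes
that act trivially on $H_1(\Sigma,\Z/2)$ form a subgroup of finite index, so they act
minimally on $\mathbb P\MF$ \cite{MP}. We may therefore take $c$ in that cone. Since
$\epsilon$ is trivial on the $\gamma_j$ and $\delta_j$, the vector $v=I(c)/2$ is integral,
and
$$
\kappa(v)(\beta_l)=\exp\big(\pi\ii\,i(\beta_l,c)\big)=\epsilon(\beta_l).
$$
This proves the claim.

Hence $\epsilon_p=1$ exactly for the $p$ in one coset of the subgroup $\ker\kappa$, which
has index $2^g$. Restricting the sum in \eqref{riem} to such a coset divides the limit by
$2^g$. This proves (2).
\end{proof}

\section{Counting differential systems and holomorphic curves}\label{sec6}

In this section we sum over the mapping class group, prove Theorem \ref{thm-main}, and
draw the consequences for curves in compact quotients of $G$.

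The following theorem originates in the work of Mirzakhani \cite{Mi1,Mi2}; for this form,
see \cite{RS} and \cite{ES}.

\begin{theorem}\label{thm-orbit}
There is a constant $b_g>0$ with the following property. For every filling geodesic
current $\alpha$, and every positive, continuous and homogeneous function $\ell$ on the
space of geodesic currents,
$$
\lim_{T\to\infty}\frac{\#\{\phi\in\Mod\mid\ell(\phi\alpha)\leq T\}}{T^n}
=\frac{\mu(\{\ell\leq1\})\ \mu(\{i(\alpha,\cdot)\leq1\})}{b_g}\, .
$$
\end{theorem}

Fix $\rho\in\QF$. The theorem applies to $\ell_\rho$, which extends to such a function on
currents \cite{EPS}. Fix also a filling sum $\alpha_0$ of simple closed curves, and put
$$
x_R(\phi)=\frac{\ell_{\rho\circ\phi}}{2R}\in\R_{\geq0}^{\cS},\qquad
\lambda=\frac{2^nB(\rho)}{b_g}\, .
$$

\begin{lemma}\label{lem-orbit}
Let $a_R(\phi)\geq0$ be uniformly bounded numbers that vanish unless
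$x_R(\phi)(\alpha_0)\leq C$, and let $J\geq0$ be a Borel function on $\MF$. Suppose that
$\limsup a_{R_k}(\phi_k)\leq J(\cF)$ whenever $R_k\to\infty$ and
$x_{R_k}(\phi_k)\to\cF\in\MF$. Then
$$
\limsup_{R\to\infty}\ R^{-n}\sum_{\phi\in\Mod}a_R(\phi)\leq\lambda\int J\,d\mu .
$$
The same holds with $\liminf$ and both inequalities reversed.
\end{lemma}

\begin{proof}
Let $\alpha$ be the sum of $\alpha_0$ and a finite nonnegative combination of elements of
$\cS$. By Theorem \ref{thm-orbit} and dominated convergence,
\begin{align*}
R^{-n}\sum_\phi e^{-x_R(\phi)(\alpha)}
&=\int_0^\infty e^{-t}\,R^{-n}\,\#\{\phi\mid\ell_\rho(\phi\alpha)\leq2Rt\}\,dt\\
&\longrightarrow\ \lambda\int_0^\infty e^{-t}\mu(\{i(\alpha,\cdot)\leq t\})\,dt
=\lambda\int e^{-i(\alpha,\cdot)}\,d\mu .
\end{align*}
Consider the finite measures
$\eta_R=R^{-n}\sum_\phi e^{-x_R(\phi)(\alpha_0)}\delta_{x_R(\phi)}$ on the Polish space
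$\R_{\geq0}^\cS$. We have just shown that the Laplace transforms of their finite
dimensional marginals converge. So $\eta_R$ converges weakly to
$\lambda e^{-i(\alpha_0,\cdot)}\mu$.

Along any sequence $R_k\to\infty$, Skorokhod's representation theorem realizes the
normalized measures as the laws of random points $x_{R_k}(\phi_k)$ that converge almost
surely. Both assertions follow from Fatou's lemma, applied to the bounded random
variables $a_{R_k}(\phi_k)\exp(x_{R_k}(\phi_k)(\alpha_0))$.
\end{proof}

Define a measure on $\Syst^*$ by
$$
\sigma_R=R^{-2n}\sum_{\phi\in\Mod}\ \sum_s\ \delta_{R^{-1}s},
$$
where $s$ runs over the isolated points of $\Mon^{-1}(\rho\circ\phi)$ in $\Syst^*$.

\begin{theorem}\label{thm-equi}
For every $\rho\in\QF$ and every continuous function $f$ with compact support in
$\Syst^*$,
$$
\lim_{R\to\infty}\int f\,d\sigma_R=c_g\,B(\rho)\int f\ d(D^*m).
$$
\end{theorem}

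\begin{proof}
Let $\Omega\subset\Syst^*$ be compact and disjoint from the zero section. By Lemma
\ref{lem-wkb}(1), the equation $\Mon(Rs)=\rho\circ\phi$ has a solution $s\in\Omega$ only
if $\ell_\rho(\phi\alpha_0)=O(R)$. This leaves $O(R^n)$ classes $\phi$. For large $R$,
Proposition \ref{prop-upper}, applied to a compact neighborhood of $\Omega$, shows that
each of them gives $O(R^n)$ solutions, all isolated. In particular, Lemma \ref{lem-orbit}
applies to
\begin{equation}\label{aR}
a_R(\phi)=R^{-n}\sum_{\Mon(Rs)=\rho\circ\phi}f(s)
\end{equation}
whenever $f\geq0$ is bounded and supported in $\Omega$.

Let $\cK'\subset\T^*$ be compact, and take for $\Omega$ the set of systems over $\cK'$
with $1\leq\|D(s)\|\leq4$. Summing over dyadic values of $R$, we find constants $C,R_0$
such that, for $r\geq R_0$,
\begin{equation}\label{dyadic}
\#\{(\phi,s)\mid\Mon(s)=\rho\circ\phi,\ s\text{ over }\cK',\
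R_0^2\leq\|D(s)\|\leq r^2\}\leq Cr^{2n}.
\end{equation}
The systems over $\cK'$ with $\|D(s)\|\leq R_0^2$ form a compact set. It meets
$\Mon^{-1}(\rho\circ\phi)$ for only finitely many $\phi$, and it contains finitely many
isolated points of each of these analytic sets. Therefore, the $\sigma_R$--measure of the
set of systems over $\cK'$ with $\|D(s)\|\leq t^2$ is at most $Ct^{2n}+o(1)$, for every
$t>0$.

So the $\sigma_R$ are locally bounded, and any limit point $\sigma$ gives no mass to the
zero section. We identify $\sigma$ in three steps.

First, let $\Omega_1\subset\Syst^*$ be a compact set of systems whose differentials are
nonzero and have a multiple zero. Let $f$ be the indicator function of a small compact
neighborhood $\Omega$ of $\Omega_1$. By Proposition \ref{prop-upper} and Corollary
\ref{cor-sep}, the upper bound in Lemma \ref{lem-orbit} applies to \eqref{aR}, with $J$
equal to a constant $C$ times the indicator function of $\cF(D(\Omega))$. The same $C$
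serves for all smaller neighborhoods. Hence
$\sigma(\Omega_1)\leq C\lambda\,\mu(\cF(D(\Omega)))$. As $\Omega$ shrinks to $\Omega_1$,
the right side tends to $C\lambda\,\mu(\cF(D(\Omega_1)))$, which is zero by (Q3).

Second, Proposition \ref{prop-local}(1) and Lemma \ref{lem-orbit} show that, on
$\cQ^*\cap\cQ^{\rm s}$, the direct image of $\sigma$ is bounded by a multiple of $m$. The
branch locus of $D$ is $m$--null. So $\sigma$ is concentrated on $\Syst^{\rm reg}$.

Third, for continuous $f\geq0$ with compact support in $\Syst^{\rm reg}$, Proposition
\ref{prop-local}(2) and Lemma \ref{lem-orbit} give
$$
\int f\,d\sigma=\frac{\lambda}{2^{2g}\pi^n}\iint D_*f\,d\nu_\cF\,d\mu(\cF)
=c_g\,B(\rho)\int f\ d(D^*m).
$$
Since $D^*m$ is also concentrated on $\Syst^{\rm reg}$, this determines $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
(1) Over $\cK$, the functions $A$ and $\|D\|$ are comparable, by Lemma \ref{lem-deg} and
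homogeneity. So the points of large area are isolated, as we saw in the preceding proof.

Choose a continuous function $w\geq0$ with compact support in $\T^*$ such that
$\sum_\phi w\circ\phi=1$ over $\cK$. Let $f(X,\theta)$ be equal to $w(X)$ if $[X]\in\cK$
and $A(X,\theta)\leq1$, and to $0$ otherwise. The equivariance of $\Mon$ and \eqref{size}
give
$$
R^{-2n}N_\rho(\cK,R^2)=\int f\,d\sigma_R,\qquad V(\cK)=\int f\ d(D^*m);
$$
the second formula is the definition of the orbifold volume. The function $f$ is bounded
and has compact support in $\Syst^*$. Its discontinuities lie over $\partial\cK$ or in
$\{A=1\}$, and both sets are $D^*m$--null. So the assertion follows from Theorem
\ref{thm-equi}.

(2) Let $U\subset\QF$ be compact. The action of $\Mod$ on $\QF$ is properly
discontinuous. So the number of $\phi$ with $\Mon(\phi s)\in U$ is bounded independently
of $s$. By Lemma \ref{lem-vol} and the change of variables formula, for every
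$\Mod$--invariant Borel set $\mathcal E\subset\Syst$,
\begin{equation}\label{mean}
\int_U\#\big(\Mon^{-1}(\rho)\cap\mathcal E\big)\ d\vol(\rho)
\leq C_U\,(D^*m)(\mathcal E/\Mod).
\end{equation}

Take $\cK$ as in (1). The length functions of the elements of $U$ are uniformly
comparable, so \eqref{dyadic} holds uniformly for $\rho\in U$. By \eqref{mean}, the systems
with $\|D(s)\|\leq R_0^2$ contribute a bounded amount to $\int_UN_\rho(\cK,L)\,d\vol$.
Hence, by dominated convergence, the limit in (1) also holds in $L^1(U)$. On the other
hand, \eqref{mean} and homogeneity give
$$
L^{-n}\int_UN_\rho(\cM\setminus\cK,L)\ d\vol(\rho)\leq C_U\,V(\cM\setminus\cK).
$$
The measure $V$ is finite, by \eqref{size}, Lemma \ref{lem-deg} and (Q2), and it is
concentrated on $\cM^*$. So $V(\cM\setminus\cK)$ can be made arbitrarily small, and (2)
follows.
\end{proof}

The function $\|D\|$ has all the properties of $A$ that were used. For it, the limit
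measure is the Masur--Veech measure itself.

\begin{corollary}\label{cor-MV}
For every $\rho\in\QF$ and every continuous function $h$ with compact support in
$\cQ^*/\Mod$,
$$
\lim_{L\to\infty}\frac1{L^{6g-6}}\sum_s h\Big(\frac{D(s)}{L}\Big)
=c_g\,d_g\,B(\rho)\int_{\cQ/\Mod}h\,dm ,
$$
where $s$ runs over the isolated points of $\Mon^{-1}(\rho)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm-equi} to $f=w\cdot(h\circ D)$, with $w$ as in the last proof, and
use Lemma \ref{lem-deg}.
\end{proof}

Every cocompact lattice in $G$ contains quasi-Fuchsian surface subgroups \cite{KM}. So the
next corollary applies to every compact quotient of $G$.

\begin{corollary}\label{cor-curves}
Let $\Gamma\subset G$ be a cocompact lattice, and let $\rho:\pi_1(\Sigma)\to\Gamma$ be
quasi-Fuchsian. Let $\cK\subset\cM^*$ be compact, with nonempty interior and with boundary
of measure zero. Consider, up to translation, the holomorphic maps
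$X\to\Gamma\backslash G$ that induce $\rho$, where $X\in\T$ and $[X]\in\cK$. For every
sufficiently large $L_0$, the number of those with $L_0\leq A\leq L$ is finite, and it is
asymptotic to
$$
c_g\,B(\rho)\,V(\cK)\,L^{6g-6}
$$
as $L\to\infty$. The proportion of them that are immersions, and at which $\Mon$ is a local
biholomorphism, tends to one.
\end{corollary}

\begin{proof}
The classes of these maps correspond, by $F\mapsto F^{-1}dF$, to the points of
$\Mon^{-1}(\rho)$ over $\cK$. So the count is Theorem \ref{thm-main}(1). The complement of
$\Syst^{\rm reg}$ in $\Syst^*$ is closed and $D^*m$--null. By Theorem \ref{thm-equi} it
contains only $o(L^{6g-6})$ of the points counted. At a point of $\Syst^{\rm reg}$ the form
$\theta$ has no zero, because $\det\theta$ has simple zeros; and $\Mon$ is a local
biholomorphism there by Lemma \ref{lem-vol}.
\end{proof}

\begin{remark}
The quantity $b_g\,c_g\,B(\rho)L^{6g-6}$ is asymptotic to $2^{-2g}$ times the number of
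integral simple multicurves $c$ with $\ell_\rho(c)\leq2L/\pi$, and $2^{2g}$ is the number
of lifts to $G$ of the projectivization of $\rho$. Corollary \ref{cor-MV} may therefore be
compared with Goldman's theorem that the projective structures with a given quasi-Fuchsian
holonomy are parametrized by multicurves \cite{Go2}. For differential systems, the
algebraic degree $d_g$ appears as an additional factor.
\end{remark}

\begin{remark}\label{rem-open}
Exhausting $\cM^*$ by compact sets in Theorem \ref{thm-main}(1) gives, for every
$\rho\in\QF$,
$$
\liminf_{L\to\infty}\ L^{-(6g-6)}N_\rho(\cM,L)\,\geq\,c_g\,B(\rho)\,V(\cM).
$$
By Theorem \ref{thm-main}(2), equality holds for almost every $\rho$. We have not proved
the matching upper bound for every individual $\rho$. That would require excluding a
concentration of systems near the degenerate Riemann surfaces and near
$\cM\setminus\cM^*$, where Proposition \ref{prop-upper} does not apply.
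\end{remark}

\end{document}
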